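# Zagier's continuity conjecture and exact asymptotics of Sudler sums at quadratic irrationals

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $P_N(x)=\prod_{n=1}^N|2\sin\pi nx|$. For $c>0$ and a rational $x$ with denominator $q=\operatorname{den}x$, put
$$Z_c(x)=\sum_{N=0}^{q-1}P_N(x)^c,\qquad h_c(x)=\log\frac{Z_c(x)}{Z_c(1/x)}\quad(x\ne0).$$
The function $Z_c$ is even and 1-periodic, and $Z_c(x)\ge P_{q-1}(x)^c=q^c$. For $c=2$ it is the invariant $J_{4_1,0}(e^{2\pi ix})$ of the figure-eight knot.

### Known results

Let $\alpha$ be a quadratic irrational with convergents $p_k/q_k$, and let $\lambda(\alpha)=\lim k^{-1}\log q_k$. Aistleitner and Borda [AB1] proved
$$\log Z_c(p_k/q_k)=cK_c(\alpha)k+O(1),\qquad \log\max_N P_N(p_k/q_k)=K_\infty(\alpha)k+O(1).$$
They left open whether the first error term can be sharpened and whether $K_\infty<K_c$ always holds. They could not evaluate $K_c(\alpha)$ for any $\alpha$ and any finite $c$. Estimates for large partial quotients are given in [BD, AB3].

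Zagier [Z] conjectured that $h_2$ extends to a function that is continuous at every irrational. The best result I know of is [AB2, Theorem 1], which proves this at irrationals with unbounded partial quotients. It leaves open all badly approximable numbers, including the quadratic ones. The existence of one-sided limits at rationals is also left open there.

### New results

**Theorem 1.** *Let $\alpha$ be a quadratic irrational whose continued fraction has period $p$, and let $c>0$. There are constants $A_0,\dots,A_{p-1}$, and a number $\theta<1$ depending only on $c$, such that*
$$\log Z_c(p_k/q_k)=cK_c(\alpha)\,k+A_{k\bmod p}+O_{\alpha,c}(\theta^k).$$
*Moreover, $K_c(\alpha)$ is strictly decreasing in $c$, and $K_c(\alpha)>K_\infty(\alpha)$.*

The asymptotic formula follows from an estimate that needs no hypothesis on the partial quotients. A *cylinder of rank $n$* is an interval $\{[0;a_1,\dots,a_{n-1},a_n+\xi]:0<\xi<1\}$.

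**Theorem 2.** *For each $c>0$ there are $C$ and $\theta<1$ such that*
$$|h_c(x)-h_c(y)|\le C\theta^n$$
*whenever the rationals $x,y$ lie in a common cylinder of rank $n\ge2$. Hence $h_c$ extends to a function that is continuous at every irrational, and Zagier's continuity conjecture holds in full. Also, $h_c$ has both one-sided limits at every rational in $(0,1)$.*

We also determine $K_2$. Under the map $x\mapsto\lceil1/x\rceil-1/x$, the fractional part of $\alpha$ eventually enters a cycle $\omega=\omega_0,\dots,\omega_{n-1}$. Put
$$\varepsilon=(\omega_0\cdots\omega_{n-1})^{-1},\qquad \mathfrak a=\mathbb Z+\mathbb Z\omega,\qquad \mathfrak a^*=(\varepsilon-1)^{-1}\mathfrak a.$$
Then $\varepsilon\mathfrak a=\mathfrak a$, and $\mathfrak a^*/\mathfrak a$ is finite. Define $E$ on this group by $E(0)=\varepsilon$ and, for $z\notin\mathfrak a$ with $(\varepsilon-1)z\in\nu\omega+\mathbb Z$ and $\nu\ge0$,
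$$E(z)=\prod_{j=0}^{n-1}\Big|S_{1/\omega_j}\Big(\frac z{\omega_0\cdots\omega_j}\Big)\Big|\ \prod_{l=0}^{\nu-1}|2\sin\pi(\varepsilon z-l\omega)|.$$
Here $S_T$ is the double sine function (1) below. Section 6 shows that $E(z)$ depends only on the class of $z$.

**Theorem 3.** *For every quadratic irrational $\alpha$ and every even integer $c>0$, the number $e^{K_c(\alpha)}$ is algebraic. The number $\varepsilon^{2K_2(\alpha)/\lambda(\alpha)}$ is the larger root of*
$$X^2-\tau X+\varepsilon^3=0,\qquad \tau=\frac{\varepsilon}{\varepsilon-1}\sum_{z\in\mathfrak a^*/\mathfrak a}E(z)^2.$$
*For the golden ratio $\varphi$,*
$$e^{2K_2(\varphi)}=\frac\varphi2\Big(1+\sqrt{3+2\sqrt5}\Big)=3.02048\ldots$$

Thus $K_2(\varphi)=0.5527\ldots$, in agreement with the numerical value $0.55$ reported in [AB1]. We do not sharpen the error term for $\max_NP_N$.

### Methods and credit

We start from a reciprocity law for $P_N$; compare [BD]. It turns $Z_c$ into a product of positive transfer operators. The main difficulty is that their weights have zeros and no uniform bound. The key step is a Harnack inequality, uniform over all continued fractions (Proposition 6). After it, the classical Doeblin–Fortet argument applies.

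Theorem 3 uses state integrals as in [GK, GZ], and the algebraicity theorem of Radchenko and Wheeler [RW]. Garoufalidis, Radchenko and Wheeler [GRW] recently proved that the cocycles of one-dimensional state integrals have algebraic traces at hyperbolic fixed points. Lemmas 8 and 9 belong to this circle of ideas, and I claim no priority for them. The point of Theorem 3 is to identify $K_c$ through an eigenvalue of the cocycle.

Throughout, $c$ is fixed, $Z=Z_c$, $h=h_c$ and $\beta=\min(1,c)$. The positive constants $C,\kappa$ depend only on $c$ unless stated otherwise, and may change from line to line.

## 2. The double sine function

For $T>1$ define
$$S_T(r)=\Big(\frac{2\pi}T\Big)^r\,\Gamma(1+r)\prod_{m\ge1}\frac{\Gamma(mT+1+r)}{\Gamma(mT-r)\,(mT)^{2r+1}}.\tag{1}$$
By Stirling's formula the factors are $1+O(m^{-2})$, locally uniformly. So $S_T$ is meromorphic and positive on $(-1,T)$, with $S_T(0)=1$ and $S_T(T)=0$. Its zeros and poles lie in $\mathbb Z+\mathbb ZT$, and the poles are $\le-1$.

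**Lemma 4.** *We have*
$$S_T(r)=2\sin(\pi r/T)\,S_T(r-1),\quad S_T(r+T)=-2\sin(\pi r)\,S_T(r),\quad S_T(r)S_T(T-1-r)=T.\tag{2}$$
*If $x=1/T$, $N\ge0$ and $N'=\lfloor Nx\rfloor$, then*
$$P_N(x)=S_T(N-N'T)\,P_{N'}(T).\tag{3}$$

*Proof.* The first identity is Euler's sine product. Truncate (1) at $m=K$ and put $y=KT$. The truncations of $S_T(r+T)/S_T(r)$ and $S_T(r)S_T(T-1-r)$ telescope to
$$\frac{(2\pi/T)^T}{\Gamma(1+r)\Gamma(-r)}\cdot\frac{\Gamma(y+T+1+r)\Gamma(y-r)}{(K!\,T^K)^{2T}},\qquad \Big(\frac{2\pi}T\Big)^{T-1}\frac{\Gamma(y+1+r)\Gamma(y+T-r)}{(K!\,T^K)^{2T}}.$$
In each expression the last fraction tends to $2\pi(T/2\pi)^T$. This proves (2).

The first identity gives $P_N(x)=|S_T(N)|$. Applying the second identity $N'$ times gives (3). ∎

For $T\ge3/2$ put $W_T(r)=S_T(r)^c$ on $[0,T]$ and $W_T(r)=0$ for $r>T$. Let $\Omega_T=\sum_{j\ge0}W_T(j)\ge1$. For $0\le r\le T$ write
$$W_T(r)=\Big(\frac{T-r}{1+T-r}\Big)^ce^{\chi(r,T)},\qquad \ell(r)=1+\log\frac{(T+1)^2}{(1+r)(1+T-r)}.$$
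Call an integer $j\ge0$ *central* if $3/4\le j/T\le9/10$. The variables $u,u'$ range over $[0,1]$.

**Lemma 5.**

(a) $|\partial_r\chi|+|\partial_T\chi|\le C\ell(r)$.

(b) $\chi(r,T)=cT\,I(r/T)+O(\log T)$, *where $I(t)=\int_0^t\log(2\sin\pi s)\,ds$ has its unique maximum on $[0,1]$ at $5/6$.*

(c) *There is $T_0\ge100$ such that for $T\ge T_0$,*
$$\sum_{j\text{ central}}\min_uW_T(j+u)\ge\kappa\Omega_T,\qquad \sum_{j\text{ not central}}\max_uW_T(j+u)\le e^{-\kappa T}\Omega_T.$$

(d) *For $T,T'\ge3/2$ with $|T-T'|\le1$,*
$$\kappa\Omega_T\le\sum_j\min_uW_T(j+u)\le\sum_j\max_uW_T(j+u)\le C\Omega_T,$$
$$\sum_j|W_T(j+u)-W_{T'}(j+u')|\le C\Omega_T\,(|u-u'|+|T-T'|)^\beta.$$
*In particular $\Omega_{T'}\asymp\Omega_T$.*

*Proof.* (a) The digamma function satisfies $\psi(\frac12+z)=\log z+\frac1{24z^2}+O(z^{-4})$ for $z\ge1$. For $m\ge2$ put $y=mT$ and $\sigma=r+\frac12$, so that $\sigma/y\le4/(3m)$ and $y-\sigma\ge1$. The logarithm of the $m$-th factor of (1) has $r$-derivative
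$$\log(1-\sigma^2/y^2)+O(y^{-2})=O(m^{-2})$$
and $T$-derivative
$$m\Big(\log\frac{y+\sigma}{y-\sigma}-\frac{2\sigma}y+O(\sigma y^{-3})\Big)=O(m^{-2}).$$
The remaining part of $e^{\chi/c}$ is
$$\frac{(2\pi)^r\,\Gamma(1+r)\,\Gamma(T+1+r)\,(1+T-r)}{T^{3r+1}\,\Gamma(1+T-r)}.$$
Both of its logarithmic derivatives are $O(\ell(r))$, since $\psi(z)=\log z+O(1)$ for $z\ge1$.

(b) For integers $0\le r\le T-1$, compare $\log S_T(r)=\sum_{n\le r}\log(2\sin(\pi n/T))$ with the integral. For other $r$ use (a).

(c), (d) Let $T$ be large. For central $j$, part (a) shows that $\log W$ is $C$-Lipschitz in both variables within distance 2 of $(j,T)$. For the other $j$, parts (a) and (b) bound both $W$ and its $\beta$-Hölder constant there by $e^{-\kappa T}\Omega_T$. Only $O(T)$ indices contribute, so all the claims follow.

For bounded $T$, the function $W$ is bounded and $\beta$-Hölder, and $\min_uW_T(u)\ge\kappa$. This gives (d) in the remaining range. ∎

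## 3. Transfer operators

For a function $f$ on $[0,1]$, let $\|f\|$ be its supremum norm and $[f]$ its $\beta$-Hölder seminorm. For $0<x\le2/3$ and $T=1/x$, define
$$L_xf(u)=\sum_{j\ge0}W_T(j+u)\,f(t_j(u)),\qquad t_j(u)=\min\{1,\,x(j+u)\}.$$
Note that
$$L_xf(0)=f(0)+L_xf(1).\tag{4}$$

Let $x^+$ be the distance from $T$ to the nearest integer. If $T+x^+\in\mathbb Z$, put $\iota(t)=t$ and $e_x=0$. Otherwise put $\iota(t)=1-t$ and $e_x=1$. Set $\mathcal L_xf=(L_xf)\circ\iota$.

For rational $x$ define the measures
$$\mu_x=\sum_{0\le N<\operatorname{den}x}P_N(x)^c\,\delta_{\{Nx\}},\qquad\bar\mu_x=\mu_x/Z(x).$$
Group the terms according to $N'=\lfloor Nx\rfloor$, which runs over $0\le N'<\operatorname{den}x^+=x\operatorname{den}x$. For $N'\ne0$ we have $\{-N'T\}=\iota(\{N'x^+\})$. Hence (3), together with (4) for $N'=0$, gives
$$\mu_x(f)=\mu_{x^+}(\mathcal L_xf)+e_xf(0).\tag{5}$$

For the rest of this section, let $x_0\in(0,\frac12]$ and $x_{k+1}=x_k^+$. We consider only indices with $x_k>0$. Put
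$$g_0=1,\qquad g_{k+1}=\mathcal L_{x_k}g_k.$$

**Proposition 6 (Harnack inequality).** *We have $\min g_k\ge\kappa\|g_k\|$ and $\sum_{i\le k}\|g_i\|\le C\|g_k\|$.*

*Proof.* Put $s_k=1-x_k$. A branch $x(j+u)$ equals $1-x$ or $1$ only when $u=\{T\}=\iota(1-x^+)$. By induction, $g_k$ is positive and continuous, and it is $C^1$ away from $s_k$.

We claim that, for a suitable constant $\Lambda\ge2$,
$$-\Lambda-\frac c{1-v}\le\frac{g_k'(t)}{g_k(t)}\le\Lambda+\frac cv,\qquad v=\{t+x_k\},\quad t\in(0,1)\setminus\{s_k\}.\tag{6}$$
This is trivial for $k=0$. Assume it up to index $k$. In Steps 1 and 2, all constants are independent of $\Lambda$. Write $x=x_k$, $T=1/x$, $s=s_k$, $g=g_k$, $G=L_xg$ and $m_k=\max_{[0,s]}g$.

*Step 1: consequences of (6).* Integrating (6) on $[0,s]$ and on $[s,1]$ gives
$$g(t)\ge e^{-\Lambda}\min(t+x,\,s-t)^c\,m_k\quad(0\le t\le s),\qquad \max_{[s,1]}g\le2^ce^\Lambda g(1).\tag{7}$$
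It follows that
$$G(u)\ge\kappa e^{-\Lambda}\Omega_Tm_k\qquad\text{if }T\ge T_0,\text{ or }u=\tfrac12,\text{ or }u=\{T\}.\tag{8}$$
Indeed, for $T\ge T_0$ use the central terms. For $T<T_0$ use the single term with $j+u=\frac12$ or $j+u=T-2$, respectively.

Let $k\ge1$. By (8) at the previous index, $m_k\ge g_k(\frac12)\ge\kappa e^{-\Lambda}m_{k-1}$. By (4),
$$g_k(1)\le g_k(0)+g_{k-1}(0)\le m_k+m_{k-1}.$$
With (7), this gives
$$\|g_k\|\le Ce^{2\Lambda}m_k,\tag{9}$$
which also holds for $k=0$.

*Step 2: the induction.* Let $u\in(0,1)\setminus\{\{T\}\}$ and $v^+=\{u-T\}$. Consider a nonzero term $G_j(u)=W_T(r)g(t)$ of $G(u)$, where $r=j+u$ and $t=xr$. Lemma 5(a) gives
$$-\frac c{T-r}-C\ell(r)\le\frac{W_T'(r)}{W_T(r)}\le C\ell(r).$$
There are two cases.

- If $t>s$, then $T-r=1-v^+$, $\ v=xv^+$ and $1-v\ge x$.
- If $t<s$, then $T-r>1$, $\ v\ge x$ and $1-v=x(T-1-r)\ge x(1-v^+)$.

Since $x\le\frac12$, in both cases
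$$-\frac\Lambda2-C\ell(r)-\frac c{1-v^+}\le\frac{G_j'(u)}{G_j(u)}\le\frac\Lambda2+C\ell(r)+\frac c{v^+}.$$
Average these inequalities with the weights $G_j/G$, and let $\bar\ell$ be the average of $\ell(r)$. Always $\bar\ell\le C\log T$. For $T\ge T_0$, Lemma 5(c), (8) and (9) also give
$$\bar\ell\le C+Ce^{3\Lambda-\kappa T}\log T.$$
Use the second bound when $T$ exceeds a large constant multiple of $\Lambda$, and the first bound otherwise. This yields $\bar\ell\le C\log\Lambda$ for every $T$.

Now fix $\Lambda$ so large that $\Lambda/2+C\log\Lambda\le\Lambda$. Then $G$ satisfies (6) with $v^+$ in place of $v$. If $u=\iota(t)$, then $\{t+x^+\}$ equals $v^+$ when $\iota$ is the identity, and $1-v^+$ when $\iota$ is the reflection. In either case (6) follows for $g_{k+1}=G\circ\iota$.

*Step 3: the lower bound.* From now on $\Lambda$ is a constant. By Lemma 5(d), $\|g_{k+1}\|\le C\Omega_T\|g_k\|$. So (8) at $u=\{T\}$ and (9) give $g_k(s_k)\ge\kappa\|g_k\|$ for every $k$.

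The upper bound in (6) now gives $g(t)\ge\kappa x^c\|g\|$ on $[0,s]$. If $T<T_0$, the term $j=0$ therefore shows that $G(u)\ge\kappa\Omega_T\|g\|$ for all $u$. If $T\ge T_0$, this follows from (8) and (9). The first assertion is proved.

Finally, $S_T(T-1)=T$ by (2). The term with $r=T-1$ thus gives $g_{k+1}(s_{k+1})\ge2^cg_k(s_k)$, and the second assertion follows. ∎

**Proposition 7 (loss of memory).** *Let $\|f\|+[f]\le1$ and $f_k=\mathcal L_{x_{k-1}}\cdots\mathcal L_{x_0}f$. Then $\operatorname{osc}(f_k/g_k)\le C\theta_0^k$, where $\theta_0<1$ depends only on $c$.*

*Proof.* Keep the notation above and let $d=|u-u'|$. Each $t_j$ is $\frac12$-Lipschitz. Lemma 5(d) and Proposition 6 give
$$G(u)\le e^{[\log g](d/2)^\beta}\sum_jW_T(j+u)g(t_j(u'))\le e^{[\log g](d/2)^\beta}(1+Cd^\beta)\,G(u').$$
Thus $[\log g_{k+1}]\le2^{-\beta}[\log g_k]+C$, and so $[\log g_k]\le C$. By the same two results, the probabilities $\pi_j(u)=G_j(u)/G(u)$ satisfy
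$$\sum_j|\pi_j(u)-\pi_j(u')|\le Cd^\beta,\qquad\sum_j\min_u\pi_j(u)\ge\kappa.\tag{10}$$

The ratios $F_k=f_k/g_k$ obey $F_{k+1}(\iota u)=\sum_j\pi_j(u)F_k(t_j(u))$. Hence $\operatorname{osc}F_k$ is nonincreasing, and $[F_{k+1}]\le2^{-\beta}[F_k]+C\operatorname{osc}F_k$. Iterating gives
$$[F_{k+m}]\le2^{-\beta m}[F_k]+C_1\operatorname{osc}F_k,$$
with $C_1\ge1$ independent of $m$.

By (10), a part of total mass $\kappa^m$ of the $m$-step average has weights independent of the starting point. Its branches are $2^{-m}$-Lipschitz. Therefore
$$\operatorname{osc}F_{k+m}\le(1-\kappa^m)\operatorname{osc}F_k+\kappa^m2^{-\beta m}[F_k].$$
Fix $m$ with $2^{-\beta m}\le1/(8C_1)$. Then $\max\{\operatorname{osc}F_k,\ [F_k]/(4C_1)\}$ contracts by the factor $1-\kappa^m/2$ every $m$ steps. ∎

## 4. Proof of Theorem 2

The symmetries of $Z$ give
$$h(x)=h(1-x)-h(1/x-1).\tag{11}$$
Both maps on the right send a cylinder of rank $n$ in $(\frac23,1)$ onto a cylinder of rank $n-1$ in $(0,\frac12)$. So it suffices to treat cylinders of rank $n\ge1$ in $(0,\frac23)$. There, (5) gives
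$$e^{h(x)}=\bar\mu_{x^+}(\mathcal L_x1)+e_x/Z(x^+)\asymp\Omega_{1/x}.\tag{12}$$
Thus $h$ has uniformly bounded oscillation on these cylinders, and we may assume that $n$ is large.

If $x=[0;a_1,a_2,\dots]$, then $x^+=[0;a_2,\dots]$ when $a_2\ge2$, and $x^+=[0;a_3+1,a_4,\dots]$ when $a_2=1$. Each step therefore lowers the rank by at most 2.

Put $x_0=x^+$, $y_0=y^+$ and $m=\lfloor(n-3)/4\rfloor$. Up to index $2m$, the two orbits are positive and use the same Möbius maps and the same $\iota$. For $k<2m$,
$$|x_{k+1}-y_{k+1}|=|1/x_k-1/y_k|\ge4|x_k-y_k|,$$
and the denominators are at least halved at each step. Consequently
$$|x_k-y_k|\le4^{-m},\qquad Z(x_k),\,Z(y_k)\ge2^{cm}\qquad(k\le m).$$

Let $\|f\|+[f]\le1$ and $k\le m$. Iterating (5) and using Proposition 6, we obtain
$$\mu_{x_0}(f)=\mu_{x_k}(f_k)+O(\|g_k\|),\qquad Z(x_0)\ge\mu_{x_k}(g_k)\ge\kappa\|g_k\|Z(x_k).\tag{13}$$
Apply the first formula also to the constant function 1. Proposition 7 then gives
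$$\bar\mu_{x_0}(f)=f_k(0)/g_k(0)+O(\theta_0^k+2^{-cm}),$$
and likewise for $y_0$.

By Lemma 5(d), for $i<m$ the operators $\mathcal L_{x_i}/\Omega_{1/x_i}$ and $\mathcal L_{y_i}/\Omega_{1/x_i}$ have the following properties:

- they are uniformly bounded in the Hölder norm and in the supremum norm;
- they map 1 to functions that are at least $\kappa$;
- their difference has norm $O(4^{-\beta m})$ from the Hölder norm to the supremum norm.

By telescoping, the two versions of $f_k(0)/g_k(0)$ differ by at most $C^k4^{-\beta m}$. Choose $k=\lfloor\eta m\rfloor$ with a small constant $\eta>0$. We get
$$|\bar\mu_{x_0}(f)-\bar\mu_{y_0}(f)|\le C\theta^n$$
for some $\theta=\theta(c)<1$.

Apply this to $\mathcal L_x1/\Omega_{1/x}$. This function has bounded Hölder norm, is at least $\kappa$, and differs from $\mathcal L_y1/\Omega_{1/x}$ by $O(4^{-\beta m})$. Then (12) gives the required estimate.

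Every irrational in $(0,1)$ lies in an open cylinder of each rank. So $h$ has a limit there, and the extension by these limits satisfies the same estimate. The relations $h(-x)=h(x)=-h(1/x)$ cover all other irrationals.

It remains to treat one-sided limits. Let $\rho\in[0,\frac23]$ be rational, and let $x\in(0,\frac23]$ tend to $\rho$ strictly from one side. We show by induction on $\operatorname{den}\rho$ that $\bar\mu_x$ converges weakly.

If $\rho=0$, Lemma 5(b),(d) give $L_xf/L_x1\to f(\frac56)$ uniformly, for every Hölder function $f$. So $\bar\mu_x\to\delta_{5/6}$ by (5).

If $\rho>0$, then $x^+\to\rho^+$ from one side, $\iota$ is eventually constant, $Z(x^+)\to\infty$, and $\mathcal L_xf$ converges uniformly. By (5), (12) and the induction hypothesis, both $\bar\mu_x$ and $h(x)$ converge. Formula (11) handles the remaining limits in $(0,1)$. ∎

## 5. Proof of Theorem 1

Let the partial quotients of $\alpha$ satisfy $a_{j+p}=a_j$ for $j>s$. Put $\alpha_j=[0;a_{j+1},a_{j+2},\dots]$ and $\xi_{j,k}=[0;a_{j+1},\dots,a_k]$. For fixed $j$, Theorem 2 gives
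$$\log Z(\xi_{j,k})-\log Z(\xi_{j+1,k})=h(\xi_{j,k})=h(\alpha_j)+O(\theta^k).$$
Since $\xi_{s+p,k+p}=\xi_{s,k}$, telescoping yields
$$\log Z(p_{k+p}/q_{k+p})-\log Z(p_k/q_k)=\sum_{j=s}^{s+p-1}h(\alpha_j)+O(\theta^k).$$
The errors are summable along each residue class modulo $p$. This proves the asymptotic formula, with
$$cK_c(\alpha)=\frac1p\sum_{j=s}^{s+p-1}h(\alpha_j).$$

For the strict inequalities, let $x_0$ be the distance from $p_k/q_k$ to $\mathbb Z$. Let $n$ be the last index with $x_n>0$, so that $n\ge k/2-O(1)$. The partial quotients are bounded, so for $i<n$ the numbers $1/x_i$ lie in a compact subset of $(2,\infty)$ depending only on $\alpha$. By Proposition 6, the probabilities $\pi_0(u)$ and $\pi_1(u)$ at these steps are both at least some $\kappa'=\kappa'(\alpha,c)>0$. Hence every $\pi_j(u)$ is at most $1-\kappa'$.

Given $0\le N_0<q_k$, put $N_{i+1}=\lfloor N_ix_i\rfloor$. Let $l$ be the first index with $N_l=0$ or $l=n$. For $i<l$ we have $N_i-N_{i+1}/x_i=j+u$, where $j\ge0$ is an integer and $u=\iota(\{N_{i+1}x_{i+1}\})$. By (3),
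$$P_{N_i}(x_i)^c\,g_i(\{N_ix_i\})=\pi_j(u)\,P_{N_{i+1}}(x_{i+1})^c\,g_{i+1}(\{N_{i+1}x_{i+1}\}).$$
Together with the lower bound in (13), this gives
$$\frac{P_{N_0}(x_0)^c}{Z(x_0)}\le C(1-\kappa')^l\,\frac{P_{N_l}(x_l)^c}{Z(x_l)}\le C(1-\kappa')^l\,2^{-c(n-l)}.$$
This is exponentially small in $k$, uniformly in $N_0$. Hence $K_\infty<K_c$.

For $c'>c$, the inequality $Z_{c'}\le Z_c\,(\max_NP_N)^{c'-c}$ now gives
$$c'K_{c'}\le cK_c+(c'-c)K_\infty<c'K_c.\qquad∎$$

## 6. Proof of Theorem 3

Let $c$ be even, so that $w(z)=(2\sin\pi z)^c$ lies in the space $\mathcal T$ of trigonometric polynomials of period 1. Put
$$\partial_xg(z)=w(z+x)g(z+x)-g(z),\qquad H_x=\mathcal T/\partial_x\mathcal T.$$
The extreme coefficients of $\partial_xe^{2\pi ikz}$, in degrees $k\pm c/2$, have modulus 1. So the functions $e^{2\pi ikz}$ with $-c/2<k\le c/2$ form a basis of $H_x$, and reduction to this basis is continuous in $x$.

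### 6.1. A finite-dimensional cocycle

A *chain* consists of integers $b_0,\dots,b_{n-1}\ge2$ and numbers $x=x_0,\dots,x_n=y$ in $(0,1)$ with $1/x_j=b_j-x_{j+1}$. For any chain put $\varepsilon=(x_0\cdots x_{n-1})^{-1}$. There are integers $0\le R<Q$, depending only on the $b_j$, such that
$$\varepsilon\equiv-Qy,\qquad \varepsilon x\equiv-Ry\pmod 1,\qquad Qx-R=1/\varepsilon.$$
Indeed, $(Q,R)=(1,0)$ for $n=1$, and prepending a step $b$ replaces $(Q,R)$ by $(bQ-R,Q)$. Define
$$F(z)=\prod_{j=0}^{n-1}S_{1/x_j}\Big(\frac z{x_0\cdots x_j}\Big)^c,\qquad F_{k,\nu}(z)=F(z)\prod_{l=1}^kw(z+lx)\prod_{l=0}^{\nu-1}w(\varepsilon z-ly),$$
with the usual reciprocal convention for products of negative length. Then
$$F_{k,\nu}(z+1)=F_{k,\nu+Q}(z),\qquad F_{k,\nu}(z+x)=F_{k+1,\nu+R}(z).\tag{14}$$
For $n=1$ this is (2). The general case follows by prepending one step at a time.

Let $\mathcal C$ consist of the two rays from $-\eta$ in the directions $-1\pm i$, oriented upwards. Here $\eta\in(0,1/\varepsilon)$ is chosen so that the contours below avoid all poles. The poles of $F$ are real and at most $-1/\varepsilon$. With (14), this gives:

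$(*)$ $F_{0,\nu}$ is holomorphic to the right of $\mathcal C$ if $\nu\ge0$, and to the right of $\mathcal C+x-1$ if $\nu\ge Q-R$.

We also need decay at infinity. The ratio $|\Gamma(s+it)|/\Gamma(s)$ is at most 1 and increases with $s>0$. Pairing $\Gamma((m-1)T+1+r)$ with $\Gamma(mT-r)$ in (1) shows that
$$|S_T(r)|\le S_T(\operatorname{Re}r)\qquad\text{for }-1<\operatorname{Re}r\le(T-1)/2.$$
This strip has width greater than 1. The first identity in (2) therefore gives
$$|S_T(r)|\le\exp\big(O(|r|)-\pi|\operatorname{Re}r|\,|\operatorname{Im}r|/T\big)$$
when $|\operatorname{Im}r|\ge1$ and $\operatorname{Re}r$ is bounded above. So each $F_{k,\nu}$ has Gaussian decay on bounded real translates of $\mathcal C$, locally uniformly in $y$. This justifies all contour shifts below.

The kernel
$$B(\zeta,u)=\big(w(\zeta)-w(u+y)\big)\cot\pi(\zeta-u-y)$$
is a trigonometric polynomial of degree at most $c/2$ in each variable. Define a finite-rank operator on $\mathcal T$, continuous in $y$, by
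$$Mf(u)=\frac\varepsilon{2i}\sum_{\nu=0}^{Q-1}\int_{\mathcal C}f(z)\,F_{0,\nu}(z)\,B(\varepsilon z-\nu y,u)\,dz.$$

**Lemma 8.** *We have $M\partial_x=0$. The induced map $H_x\to H_y$ is the composition of the maps of the individual steps. If $c=2$ and $x=y$, its determinant is $\varepsilon^3$.*

*Proof.* Put $U_\nu(z)=g(z)F_{0,\nu}(z)B(\varepsilon z-\nu y,u)$. By (14), the $\nu$-th integrand for $f=\partial_xg$ is $U_{\nu-R}(z+x)-U_\nu(z)$. If $\nu<R$, rewrite the first term as $U_{\nu-R+Q}(z+x-1)$. By $(*)$, the shifts by $x$ and $x-1$ do not change the integrals. The sum therefore cancels.

*Composition.* Let $x,y$ be rational, with denominators $q,q'$, so that $\varepsilon=q/q'$. The equation $w(\xi)=1$ has exactly $c$ distinct solutions in $\mathbb C/\mathbb Z$. For each of them put $\Theta=(\xi+\mathbb Z)/q$ and $\Theta'=\varepsilon\Theta$. Since $\prod_{u\in\Theta'/\mathbb Z}w(u)=w(\xi)=1$, there is a nowhere vanishing 1-periodic function $m'$ on $\Theta'$ with
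$$m'(u)=w(u)\,m'(u-y).$$
The functional $\langle m',f\rangle=\sum_{u\in\Theta'/\mathbb Z}m'(u)f(u)$ vanishes on $\partial_y\mathcal T$. These $c$ functionals have disjoint supports, so they form a basis of $H_y^*$.

By (14), the function $m(t)=F(t)m'(\varepsilon t)$ on $\Theta$ is 1-periodic and satisfies $m(t)=w(t)m(t-x)$. Put $V(\zeta)=\sum_{u\in\Theta'/\mathbb Z}m'(u)\cot\pi(\zeta-u)$. Then
$$\langle m',B(\zeta,\cdot)\rangle=w(\zeta)V(\zeta-y)-V(\zeta).\tag{15}$$
The sum over $\nu$ now telescopes, and the residue theorem gives
$$\langle m',Mf\rangle=\frac\varepsilon{2i}\Big(\int_{\mathcal C+1}-\int_{\mathcal C}\Big)f(z)F(z)V(\varepsilon z)\,dz=\langle m,f\rangle.\tag{16}$$
The operation $m'\mapsto m$ is the composition of its one-step versions. This proves the composition rule for rational chains, and continuity extends it to all chains.

*Determinant.* Let $c=2$, and use the basis $1,\ s(t)=\sin2\pi(t+x)$ of $H_x$. For rational $x$, let $m_\pm$ correspond to $\xi=\pm\frac16$. Their recursions show that $\Pi=m_+(t)m_-(-t-x)$ is independent of $t$. Put
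$$\Delta=\langle m_+,1\rangle\langle m_-,s\rangle-\langle m_+,s\rangle\langle m_-,1\rangle.$$
With $x$ in place of $y$, the kernel satisfies $B(-t-x,u)=2(s(u)-s(t))$. Apply (15) to $m_-$ at $\zeta=\delta-t-x$, sum against $m_+(t)$, and shift $t$ in the first term. This gives
$$2\Delta=\lim_{\delta\to0}\sum_tm_+(t)\Big(\frac{w(t-\delta)}{w(t)}-1\Big)V(\delta-t-x)=-2\Pi\sum_t\cot\pi t=-2\sqrt3\,q\,\Pi.$$

For a single step with $T=1/x$ we have $q=Tq'$. The last identity in (2) gives $\Pi=m_+(t)m_-(1-x-t)=T^2\Pi'$, where primes refer to $y$. By (16), the determinant of this step is $\Delta/\Delta'=T^3$. Multiplying over the steps and using continuity completes the proof. ∎

**Lemma 9.** *For a closed chain, $x=y=\omega$, the trace of $M$ on $H_\omega$ is*
$$\frac\varepsilon{\varepsilon-1}\sum_{z\in\mathfrak a^*/\mathfrak a}E(z)^c.$$

*Proof.* Since $M\partial_\omega=0$, the trace equals the trace on $\mathcal T$. This is the integral of the kernel along $u=z$. Put
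$$D_\nu(z)=F_{0,\nu}(z)\cot\pi\big((\varepsilon-1)z-\nu\omega\big).$$
By (14),
$$F_{0,\nu}(z)B(\varepsilon z-\nu\omega,z)=D_{\nu+1}(z)-D_{\nu-R}(z+\omega),\qquad D_\nu(z+1)=D_{\nu+Q}(z).$$
Hence
$$\operatorname{tr}M=\frac\varepsilon{2i}\sum_{\nu=1}^Q\Big(\int_{\mathcal C}-\int_{\mathcal C+\omega-e_\nu}\Big)D_\nu(z)\,dz,$$
where $e_\nu=1$ if $\nu\ge Q-R$ and $e_\nu=0$ otherwise. By $(*)$, only the poles of the cotangent contribute.

For $z\in\mathfrak a^*$ define $\nu(z)$ by $(\varepsilon-1)z\in\nu(z)\omega+\mathbb Z$. Then
$$\nu(z+1)=\nu(z)-Q,\qquad\nu(z+\omega)=\nu(z)-R-1.$$
Put $\mathcal E(z)=F_{0,\nu(z)}(z)$, which is 1-periodic by (14). Let $Y(z)=1$ if the representative of $z+\mathbb Z$ with $1\le\nu\le Q$ is less than $-\eta$, and let $Y(z)=0$ otherwise. The residue theorem gives
$$\operatorname{tr}M=\frac\varepsilon{\varepsilon-1}\sum_{z\in\mathfrak a^*/\mathbb Z}\big(Y(z)-Y(z-\omega)\big)\,\mathcal E(z).\tag{17}$$

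By (14) again,
$$\frac{\mathcal E(z+\omega)}{\mathcal E(z)}=\lim_{\delta\to0}\frac{w(z+\omega+\delta)}{w(z+\omega+\varepsilon\delta)}.$$
So $\mathcal E$ is constant on each nonzero class modulo $\mathfrak a$, where it equals $E^c$. On the zero class, $\mathcal E(N\omega)=1$ for $N\ge0$ and $\mathcal E(N\omega)=\varepsilon^c$ for $N<0$.

The 1-periodic quantity $z+\nu(z)/Q$ changes by $(\varepsilon^{-1}-1)/Q<0$ under $z\mapsto z+\omega$. Therefore $Y(z+N\omega)$ is 1 for large positive $N$ and 0 for large negative $N$. By telescoping, each nonzero class contributes $E(z)^c$ to the sum in (17). Since $Y(-\omega)=1$, the zero class contributes $\varepsilon^c$. ∎

### 6.2. The growth rate is an eigenvalue

Put $X=\exp\sum_{j<n}h(\omega_j)$. We first show that
$$X=\varepsilon^{cK_c(\alpha)/\lambda(\alpha)}.\tag{18}$$
For $g\in\mathrm{PGL}_2(\mathbb Z)$ and irrational $\xi$, consider
$$\lim_{x\to\xi}\log\frac{Z(gx)}{Z(x)}\qquad\text{and}\qquad\lim_{x\to\xi}\log\frac{\operatorname{den}gx}{\operatorname{den}x}.$$
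The first limit exists by Theorem 2, because $x+1$, $-x$ and $1/x$ generate the group. The second exists trivially. Both are cocycles.

The stabilizer of a quadratic $\xi$ is infinite cyclic. On it the two cocycles are homomorphisms, hence proportional, and their ratio depends only on the orbit of $\xi$. At $\alpha$, the element that shifts the convergents by one period gives the ratio $cK_c/\lambda$. At $\omega$, the closed chain gives the ratio $\log X/\log\varepsilon$. This proves (18).

Next we show that $X$ is an eigenvalue of $M$ on $H_\omega$. Consider one rational step $1/x=b-y$. Let $m,m'$ be the mass functions of $\mu_x,\mu_y$, extended periodically. By (3), $m(t)=F(t)m'(t/x)$ for $0\le t<1$. Also
$$m'(u)=w(u)m'(u-y)+1_{\mathbb Z}(u).\tag{19}$$
So (15) holds with the extra term $\cot\pi\zeta$ on the right, and the computation (16) becomes
$$\mu_y(Mf)=\mu_x(f)+\frac1{2ix}\int_{\mathcal C}f(z)F(z)\cot(\pi z/x)\,dz.\tag{20}$$
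The last term is locally bounded in $x$, uniformly for bounded $f$ of degree at most $c/2$.

Choose rationals $y\to\omega$ such that $\bar\mu_y$ converges weakly to a probability measure $\mu$. Since $Z(y)\to\infty$, (19) shows that $\mu$ vanishes on $\partial_\omega\mathcal T$.

Fix $k\ge1$, and consider the chain that ends at $y$ and whose digits are $k$ copies of the period. Let $x$ be its initial point. Theorem 2 gives $Z(x)/Z(y)\to X^k$. Now apply (20) at each step, starting from $f=1$, divide by $Z(y)$, and pass to the limit. Lemma 8 yields
$$\mu(M^k1)=X^k,$$
which also holds for $k=0$. By the Cayley–Hamilton theorem, $X$ is a root of the characteristic polynomial of $M$ on $H_\omega$.

For $c=2$, Lemmas 8 and 9 give $X^2-\tau X+\varepsilon^3=0$. Since $Z(x)\ge(\operatorname{den}x)^2$, (18) gives $X\ge\varepsilon^2$. So $X$ is the larger root.

For the golden ratio we have $n=1$, $\omega=\varphi^{-2}$ and $\varepsilon=\varphi^2$. Since $\varepsilon-1=\varphi$ is a unit, $\mathfrak a^*=\mathfrak a$ and $\tau=\varphi^5$. Here $\sqrt X=e^{2K_2(\varphi)}$, and
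$$\big(\sqrt X-\varphi^3/\sqrt X\big)^2=\varphi^5-2\varphi^3=\varphi^2.$$
Solving for $\sqrt X$ gives the stated value.

### 6.3. Algebraicity

We use [RW, Theorem 1]. Let $\gamma\in\mathrm{SL}_2(\mathbb Z)$ have trace greater than 2, lower row $(\gamma_{21},\gamma_{22})$ with $\gamma_{21}>0$, and fixed point $T$. Put $\varepsilon=\gamma_{21}T+\gamma_{22}$, and let $\Phi_{\gamma,m,n}$ be the modular quantum dilogarithm of that paper. The theorem states that
$$\Phi_{\gamma,u_1,0}\Big(\frac{u_1T+u_2}{\varepsilon^{-1}-1};\,T\Big)\in\overline{\mathbb Q}\qquad\text{for }(u_1,u_2)\in\mathbb Z^2\setminus\mathbb Z^2(\gamma-I).$$

To match normalizations, let $\mathcal S$ be Shintani's double sine function. For irrational $T$, the equations (2) and the normalization $S_T(0)=1$ identify $S_T(r)$ with $\sqrt T/\mathcal S(1+r;T)$. For real $r$, the modulus $|\mathcal S(1+r;T)|$ equals that of Faddeev's function $\Phi_{S,0,0}(r;T)$ [RW, §2.3].

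Now take $T=1/\omega_{n-1}\equiv-\omega\pmod1$, and let $\gamma$ be the matrix of the period of its minus continued fraction. The product formula and shift relations of [RW, §2.2] give
$$E(z)=\sqrt\varepsilon\;\big|\Phi_{\gamma,\nu(z),0}(\varepsilon z;T)\big|^{-1}\qquad(z\in\mathfrak a^*\setminus\mathfrak a).$$
Moreover $(\varepsilon^{-1}-1)\varepsilon z\in\nu(z)T+\mathbb Z$, and the excluded pairs $(u_1,u_2)$ correspond exactly to $z\in\mathfrak a$. Hence every $E(z)$ is algebraic.

Apply this and Lemma 9 to each multiple of the period. By Lemma 8, $\operatorname{tr}M^k$ is algebraic for all $k\ge1$. By Newton's identities, the characteristic polynomial of $M$ has algebraic coefficients. So $X$ is algebraic.

Finally, $\varepsilon$ and $e^{p\lambda(\alpha)}$ are units greater than 1 in the same real quadratic field, so $\lambda(\alpha)/\log\varepsilon$ is rational. By (18), $e^{K_c(\alpha)}$ is a rational power of $X$, and is therefore algebraic. ∎

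## References

- [AB1] C. Aistleitner, B. Borda, *Quantum invariants of hyperbolic knots and extreme values of trigonometric products*, Math. Z. 302 (2022).
- [AB2] C. Aistleitner, B. Borda, *A conjecture of Zagier and the value distribution of quantum modular forms*, J. Eur. Math. Soc. 27 (2025), 5043–5092.
- [AB3] C. Aistleitner, B. Borda, *Maximizing Sudler products via Ostrowski expansions and cotangent sums*, arXiv:2104.01379.
- [BD] S. Bettin, S. Drappeau, *Modularity and value distribution of quantum invariants of hyperbolic knots*, arXiv:1905.02045.
- [GK] S. Garoufalidis, R. Kashaev, *Evaluation of state integrals at rational points*, Commun. Number Theory Phys. 9 (2015).
- [GRW] S. Garoufalidis, D. Radchenko, C. Wheeler, *Real quadratic fields and finite quantum dilogarithms II: traces of quantum modular cocycles*, arXiv:2611.12257.
- [GZ] S. Garoufalidis, D. Zagier, *Knots, perturbative series and quantum modularity*, arXiv:2111.06645.
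- [RW] D. Radchenko, C. Wheeler, *Real quadratic fields and finite quantum dilogarithms I*, arXiv:2609.21892.
- [Z] D. Zagier, *Quantum modular forms*, in: Quanta of Maths, Clay Math. Proc. 11 (2010), 659–675.
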